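\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\begin{document}

\title{The bi-Lipschitz class of a Poisson process\\in the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that, for two independent Poisson processes of arbitrary intensities in the hyperbolic plane, there is almost surely a bi-Lipschitz homeomorphism of the plane that maps one exactly onto the other. In particular, the unit disc punctured at a hyperbolic Poisson process has a deterministic quasiconformal type. The corresponding bi-Lipschitz statement is false in every Euclidean space, including the line, where independent Poisson processes are known to be quasi-isometric. When the points carry independent marks from a countable set, the homeomorphism can be chosen to preserve the marks if and only if their distribution has finite R\'enyi entropy of some order less than one. The proof combines a fractional moment bound with a percolation estimate for the set on which two independent cascades of circle maps agree.
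\end{abstract}

\section{Introduction}

A basic question about a random metric space is whether two independent samples of it have the same geometry. For random subsets of a homogeneous space, questions of this kind were raised by Ab\'ert, Szegedy and Benjamini in terms of quasi-isometry; see \cite{Peled} for their history and the first quantitative results. Basu and Sly \cite{BS} proved that two independent Poisson processes on the line are quasi-isometric, and the related Lipschitz embedding problem for random fields was treated in \cite{BSS}. In the opposite direction, Li, Yu and Zheng \cite{LYZ} showed that independent Bernoulli subsets of a product of two regular trees are not quasi-isometric. They also report a positive result of Athreya and Troscheit for certain Galton--Watson trees. For deterministic point sets, it is well known that bi-Lipschitz equivalence is a different problem from quasi-isometry. Two separated nets in the Euclidean plane need not be bi-Lipschitz equivalent \cite{BK}, \cite{McM}, whereas two separated nets in the hyperbolic plane always are \cite{Bog}, \cite{Whyte}. A Poisson process is neither separated nor a net, so these theorems do not apply to it.

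In this article we solve the bi-Lipschitz problem for Poisson processes in the hyperbolic plane $(\HH,d)$. Call two subsets of $\HH$ {\it $K$-equivalent} if one is mapped onto the other by an orientation-preserving homeomorphism $F:\HH\rightarrow\HH$ satisfying
\[K^{-1}d(z,w)\leq d(F(z),F(w))\leq Kd(z,w),\hspace{20pt}\forall z,w\in\HH.\]
Our main result, Theorem \ref{main}, is that {\it independent Poisson processes $X$ and $Y$ in $\HH$, of any constant intensities, are almost surely $K$-equivalent for a deterministic $K$}. More generally, suppose that the points of both processes carry independent marks with a common distribution $q$ on a countable set, and that $F$ is required to preserve marks. We prove that the conclusion then holds if and only if the following condition is satisfied.
\smallskip
\\
{\bf (A) } $\sum_s q(s)^{1-m}<\infty$ for some $m\in(0,1)$.
\smallskip

A quasi-isometry may merge nearby points and miss its target by a bounded amount, so it only has to respect the large holes of the process. An equivalence must match every point. The process $X$ contains arbitrarily close pairs, clusters nested over arbitrarily many scales, and arbitrarily large regions in which it is as dense as we please. Each of these must be sent to a copy in $Y$ with the same number of points and uniformly bounded distortion. In Euclidean space the close pairs alone make this impossible (Proposition \ref{euclid}), so on the line the bi-Lipschitz and quasi-isometric problems have opposite answers.

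We do not search for partners of these rare configurations one at a time. Instead, we construct a random area-preserving bi-Lipschitz map $G$, independent of $X$, which is so unpredictable that knowledge of $X$ reveals very little about $G^{-1}(X)$. Heuristically, $Y$ is then a plausible value of $G^{-1}(X)$, up to a small displacement of each point. The boundary values of $G$ are given by a cascade of circle maps, which is studied in Section \ref{cascade}. The main estimate there, Proposition \ref{perc}, says that the locations and scales at which two independent cascades agree behave like a subcritical percolation cluster. In Section \ref{maps} we extend the cascade to $\HH$ and show that, if $\tilde G$ is an independent copy of $G$, then every approximately periodic orbit of $\tilde G^{-1}\circ G$ visits this cluster. In Section \ref{class} these two facts are used to bound the moment of order $1+m$ of a likelihood ratio. The use of overlaps of two independent copies follows the method of unpredictable paths \cite{BPP}, and moments of order slightly above one are a classical tool for cascades \cite{KP}.

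Two examples illustrate the results. For unmarked processes in the disc model $\DD$, the Riemann surface $\DD\setminus X$ is almost surely quasiconformally equivalent to one fixed surface, whatever the intensity (Corollary \ref{qc}). For marks in the integers $s\geq2$, condition (A) holds for every power law $q(s)\propto s^{-\beta}$ with $\beta>1$. It fails for $q(s)\propto s^{-1}(\log s)^{-3}$, even though this distribution has finite Shannon entropy.

Our argument uses the order structure of the boundary circle, and we make no claim about hyperbolic spaces of higher dimension, or about the best value of $K$. Throughout, $c$ and $C$ denote deterministic positive constants that may change from line to line and may depend on parameters fixed earlier. We write $u\asymp v$ if $cu\leq v\leq Cu$. Standard facts about Poisson processes can be found in \cite{LP}.

\section{A cascade of circle maps}\label{cascade}

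Fix $m\in(0,\frac18]$. Choose an integer $b\geq64$ so large that $\kappa:=33/b$ satisfies $\kappa^{m/4}\leq1/60$, and set
\[\theta:=m/8,\hspace{20pt}\eta:=b^{-1/\theta}.\]
Thus $b\eta^\theta=1$ and $\eta^{1/2}\leq1/b$. Let $\chi:\RR\rightarrow[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $0\leq\chi'\leq2$. Let $\psi:\RR\rightarrow[0,\frac14]$ be smooth, supported in $[-1,1]$ and positive on $[-\frac12,\frac12]$, with $|\psi'|\leq\frac14$. We write $\|x\|$ for the distance from $x$ to $\ZZ$.

Take independent random variables $U_{n,j}$, $\xi_{n,j}$, indexed by $n\geq1$ and $j\in\ZZ/b^n\ZZ$, with $U_{n,j}$ uniform on $[\frac14,\frac12]$ and $\xi_{n,j}$ uniform on $[0,1]$. These two variables are said to have {\it level} $n$ and {\it location} $jb^{-n}\in\RR/\ZZ$, and we call the whole family the {\it cascade}. For $x\in\RR$, put $t=b^nx$ and $j=\lfloor t\rfloor$, and define $\phi_n(x)$ by
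\[b^n\phi_n(x):=\eta t+(1-\eta)\left(j+\chi\left(\tfrac b8(t-j-U_{n,j})\right)\right)+\eta\sum_{i\in\ZZ}\xi_{n,i}\psi(t-i).\]
This is a smooth random staircase with $\phi_n(x+1)=\phi_n(x)+1$. It is steep only on the intervals $b^{-n}[j+U_{n,j},\,j+U_{n,j}+8/b]$, which we call the {\it ramps} of level $n$. More precisely,
\begin{equation}\label{basic}
|\phi_n(x)-x|\leq b^{-n},\hspace{20pt}\eta/2\leq\phi_n'\leq b/2,\hspace{20pt}|\phi_n''|\leq Cb^n,
\end{equation}
and $\phi_n'\leq2\eta$ off the ramps.

For $0\leq a\leq n$, let $f_{a,n}:=\phi_{a+1}\circ\dots\circ\phi_n$, which is the identity if $a=n$. By (\ref{basic}),
\begin{equation}\label{move}
|f_{a,n}(x)-x|\leq2b^{-a-1},
\end{equation}
and $|f_{a,n+1}-f_{a,n}|\leq(b/2)^{n-a}b^{-n-1}$. Hence $f_{a,n}$ converges uniformly to a function $f_{a,\infty}$, which also satisfies (\ref{move}). We write $f_n:=f_{0,n}$ and $f:=f_{0,\infty}$, so that $f=f_n\circ f_{n,\infty}$. The scaling factors of these maps are
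\begin{equation}\label{rdef}
r_{a,n}(x):=b^{a-n}f_{a,n}'(x)=\prod_{j=a+1}^n\frac{\phi_j'(f_{j,n}(x))}{b}\leq1,\hspace{20pt}\ell_n(x):=r_{0,n}(x).
\end{equation}
We will also need the centred map
\[g(x):=f(x)-\int_0^1(f(u)-u)\,du,\]
which satisfies $|g(x)-x|\leq4/b$. Since $\phi_j(y)$ and $\phi_j'(y)$ involve only variables located within $b^{-j}$ of $y$, the bound (\ref{move}) gives the following locality property.
\smallskip
\\
{\bf (L) } For fixed $x$, the quantities $f_{a,n}(x)$ and $r_{a,n}(x)$ are functions of the variables that have some level $j\in(a,n]$ and are located within $2b^{-j}$ of $x$.
\smallskip

Our first lemma identifies $\ell_n(x)$ as the size of the image under $f$ of an interval of length $b^{-n}$ at $x$.

\begin{lemma}\label{geom} For every realisation of the cascade and $0\leq a\leq n$,\\
(a) $\ell_n(x)\asymp\ell_n(y)$ whenever $|x-y|\leq b^{2-n}$.\\
(b) $\ell_n(x)\asymp\ell_a(x)r_{a,n}(x)$ and $|f(x)-f_n(x)|\leq C\ell_n(x)$.\\
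(c) $|f(x)-f(y)|\asymp\ell_n(x)$ whenever $4b^{-n-1}<|x-y|\leq4b^{-n}$.
\end{lemma}
\begin{proof} The chain rule and (\ref{basic}) give
\[|(\log f_n')'|\leq\sum_{j=1}^nCb^j(b/2)^{n-j}\leq Cb^n,\]
which implies (a). Part (b) follows from (a) and (\ref{move}), on writing $f_n=f_a\circ f_{a,n}$ and $f=f_n\circ f_{n,\infty}$. In particular $\ell_{n+1}\asymp\ell_n$. In the situation of (c), the distance between $f_{n+1,\infty}(x)$ and $f_{n+1,\infty}(y)$ lies between $b^{-n-1}$ and $5b^{-n}$. By (a), we have $f_{n+1}'\asymp b^n\ell_n(x)$ between these two points, and (c) follows.
\end{proof}

By part (c), $f$ is strictly increasing and $f(x+t)-f(x)\asymp f(x)-f(x-t)$ for $0<t\leq1$. Thus $g$ induces a quasisymmetric homeomorphism of $\RR/\ZZ$, with a deterministic quasisymmetry constant.

The next lemma contains the estimates needed along a single branch of the cascade. Part (a) is useful when the scaling factor is small, and part (b) when it is not.

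\begin{lemma}\label{branch} Let $0\leq a\leq n$, $x,y\in\RR$, $r>0$, and let $J$ be an interval. Then\\
(a) $P(g(x)\in J)\leq C|J|$, and if $a<n$ then $P(f_{a,n}(x)\in J)\leq Cb^a|J|$.\\
(b) $P(r_{a,n}(x)\geq r)\leq r^{-1/2}\kappa^{n-a}$.\\
(c) for every realisation of the cascade,
\[\sum_{u\in b^{-n}\ZZ:\:|u-y|\leq4b^{-a}}r_{a,n}(u)^\theta\leq C\,15^{n-a}.\]
\end{lemma}
\begin{proof} If $a<n$, then $f_{a,n}(x)=\phi_{a+1}(w)$, where $w=f_{a+1,n}(x)$ is independent of the variables of level $a+1$. Given $w$, choose $j$ with $|b^{a+1}w-j|\leq\frac12$. Then $\phi_{a+1}(w)$ is an affine function of $\xi_{a+1,j}$ with slope at least $cb^{-a}$, which proves the second claim in (a). For the first, put $h=f_{1,\infty}$, so that
\[g(x)=\phi_1(h(x))-\int_0^1\phi_1(h(u))\,du+\tfrac12.\]
Choose $j$ with $\|x-j/b\|\geq2/b$. By (\ref{move}), the first term does not involve $\xi_{1,j}$. The integral is an affine function of $\xi_{1,j}$ with slope $\eta b^{-1}\int_\RR\psi(bh(u)-j)\,du$. This slope is at least $c$, since $|bh(u)-j|\leq\frac12$ whenever $|bu-j|\leq\frac14$. Conditioning on all the other variables completes the proof of (a).

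A fixed point $w$ lies in a ramp of level $j$ with probability at most $32/b$. Therefore
\[E\left((\phi_j'(w)/b)^{1/2}\right)\leq32/b+\eta^{1/2}\leq\kappa.\]
Integrating out the levels $a+1,\dots,n$ of the product (\ref{rdef}), in this order, gives $E(r_{a,n}(x)^{1/2})\leq\kappa^{n-a}$. Markov's inequality yields (b).

For (c) we may assume $a<n$. Call $[ib^{-j},(i+1)b^{-j})$ an interval of level $j$. Set $w_j(u):=1$ if the interval of level $j+1$ containing $u$ comes within $2b^{-j-1}$ of a ramp of level $j$, and $w_j(u):=\eta$ otherwise. By (\ref{move}) and (\ref{rdef}), $r_{a,n}(u)\leq\prod_{j=a+1}^{n-1}w_j(u)$. Among the $b$ intervals of level $j+1$ inside an interval of level $j$, at most $14$ have $w_j=1$. The sum of $w_j^\theta$ over all $b$ of them is thus at most $14+b\eta^\theta=15$. Consequently each interval of level $a+1$ contributes at most $15^{n-a-1}$ to the sum in (c), and at most $8b+2$ such intervals are involved.
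\end{proof}

We now compare two cascades. A {\it site} is a pair $v=(n,x)$ with $n\geq0$ and $x\in b^{-n}\ZZ\cap[0,1)$, and we write $\ell(v):=\ell_n(x)$. For sites $v=(n,x)$ and $v'=(n',x')$, let $v\wedge v'$ be the largest integer $a\in[0,\min\{n,n'\}]$ such that $\|x-x'\|\leq4b^{-a}$. If $a=v\wedge v'$, and $x'$ is shifted by an integer so that $|x-x'|=\|x-x'\|$, then
\begin{equation}\label{meet}
\ell_a(x)\asymp\ell(v)+\ell(v')+|g(x)-g(x')|.
\end{equation}
Indeed, by Lemma \ref{geom} and monotonicity, each term on the right is at most $C\ell_a(x)$. If $a=\min\{n,n'\}$, then one of the first two terms is comparable to $\ell_a(x)$. Otherwise $|x-x'|>4b^{-a-1}$, and the third term is comparable to $\ell_a(x)$.

Take an independent copy of the cascade, and mark the associated objects with a tilde. We write $\tilde P$ for probability with respect to the copy alone, everything else being held fixed. Given $D\geq1$, call a site $v=(n,x)$ {\it open} if
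\[|\tilde g(x)-g(x)|\leq D\ell(v),\hspace{20pt}D^{-1}\ell(v)\leq\tilde\ell(v)\leq D\ell(v).\]

\begin{proposition}\label{perc} For each $D\geq1$ there is a constant $C$ such that, for every realisation of the first cascade,
\[\sum_{B:\:|B|=k}\tilde P(\mbox{all sites of $B$ are open})^m\leq C^k,\hspace{20pt}\forall k\geq1,\]
where the sum is over sets of $k$ sites.
\end{proposition}
\begin{proof} We begin by decomposing $B$ into branches. Enumerate its sites $v_i=(n_i,x_i)$ as follows, breaking ties by a fixed rule. Let $v_1$ minimise $\ell(v)$ over $B$, and set $a_1:=0$. For $i\geq2$, let $v_i$ minimise $\max_{h<i}v\wedge v_h$ over the remaining sites $v$, and let $a_i$ be the minimal value. Then $a_1\leq a_2\leq\dots\leq a_k$. Each $i\geq2$ has a parent $\pi(i)<i$ with $v_i\wedge v_{\pi(i)}=a_i$, and so
\begin{equation}\label{tree}
a_{\pi(i)}\leq a_i\leq\min\{n_i,n_{\pi(i)}\},\hspace{20pt}\|x_i-x_{\pi(i)}\|\leq4b^{-a_i}.
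\end{equation}
Put $d_i:=n_i-a_i$, $r_i:=r_{a_i,n_i}(x_i)$ and
\[u_i:=r_i^{1/4}\kappa^{d_i/2}\geq\min\{r_i,\,r_i^{-1/2}\kappa^{d_i}\}.\]
All of these are determined by $B$ and the first cascade. Since $r_1=\ell(v_1)$, parts (a) and (b) of Lemma \ref{branch} give
\begin{equation}\label{first}
\tilde P(v_1\mbox{ is open})\leq Cu_1.
\end{equation}

For $i\geq2$, let $E_i$ be the event that the following three inequalities hold:
\begin{eqnarray}
\left|\tilde f_{n_i}(x_i)-\tilde f_{n_1}(x_1)-f(x_i)+f(x_1)\right|&\leq&C_1\ell(v_i),\label{e1}\\
\tilde\ell_{a_i}(x_i)&\geq&\ell_{a_i}(x_i)/C_1,\label{e2}\\
\tilde r_{a_i,n_i}(x_i)&\geq&r_i/C_1.\label{e3}
\end{eqnarray}
We claim that, for a suitable $C_1=C_1(D)$, each $E_i$ occurs if all sites of $B$ are open. Inequality (\ref{e1}) follows from Lemma \ref{geom}(b), because centring does not change increments and $\ell(v_1)\leq\ell(v_i)$. As $v_i$ and $v_{\pi(i)}$ are both open, the right-hand side of (\ref{meet}) for this pair takes comparable values in the two cascades. Hence $\tilde\ell_{a_i}(x_i)\asymp\ell_{a_i}(x_i)$, which gives (\ref{e2}). Dividing $\tilde\ell(v_i)\asymp\ell(v_i)$ by this relation and using Lemma \ref{geom}(b) gives (\ref{e3}).

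Let $W_i$ be the set of variables of the second cascade that have some level $j\in(a_i,n_i]$ and are located within $2b^{-j}$ of $x_i$. If $h<i$, then no variable in $W_i$ can have level $j\leq n_h$ and be located within $2b^{-j}$ of $x_h$, since this would imply $v_i\wedge v_h\geq j>a_i$. Condition on all the variables outside $W_i$. By (L), this determines the events $E_2,\dots,E_{i-1}$, the number $\tilde f_{n_1}(x_1)$ and the function $\tilde f_{a_i}$. It does not alter the laws of $\tilde f_{a_i,n_i}(x_i)$ and $\tilde r_{a_i,n_i}(x_i)$.

If (\ref{e2}) holds, then $\tilde f_{a_i}'\geq cb^{a_i}\ell_{a_i}(x_i)$ on the $b^{-a_i}$-neighbourhood of $x_i$, and this neighbourhood contains $\tilde f_{a_i,n_i}(x_i)$. Since $\tilde f_{n_i}=\tilde f_{a_i}\circ\tilde f_{a_i,n_i}$, inequality (\ref{e1}) then confines $\tilde f_{a_i,n_i}(x_i)$ to an interval, determined by the conditioning, of length at most
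\[Cb^{-a_i}\ell(v_i)/\ell_{a_i}(x_i)\leq Cb^{-a_i}r_i.\]
When $d_i>0$, Lemma \ref{branch}(a) therefore bounds the conditional probability of $E_i$ by $Cr_i$, while (\ref{e3}) and Lemma \ref{branch}(b) bound it by $Cr_i^{-1/2}\kappa^{d_i}$. It is thus at most $Cu_i$. This is also true when $d_i=0$, as then $u_i=1$. By induction, $\tilde P(E_2\cap\dots\cap E_k)\leq\prod_{i=2}^kCu_i$. Taking the geometric mean of this bound and (\ref{first}), and recalling the choice of $\theta$ and $b$, we obtain
\begin{equation}\label{product}
\tilde P(\mbox{all sites of $B$ are open})^m\leq C^k\prod_{i=1}^ku_i^{m/2}\leq C^k\prod_{i=1}^kr_i^\theta\,60^{-d_i}.
\end{equation}

It remains to sum over $B$. The parent map, with children ordered by their indices, defines a rooted plane tree with $k$ vertices, and there are at most $4^k$ such trees. The set $B$ can be recovered from the tree and the triples $(a_i,n_i,x_i)$ at its vertices. Fix the tree, and consider a vertex $i$ with $h_i$ children. The values of $a$ at these children form a non-decreasing sequence in $[a_i,n_i]$, for which there are $\binom{d_i+h_i}{h_i}\leq2^{d_i+h_i}$ choices. Given $a_i$ and $x_{\pi(i)}$, sum the $i$th factor of (\ref{product}) over these choices and over $x_i$ and $d_i$. By (\ref{tree}) and Lemma \ref{branch}(c), the result is at most
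\[\sum_{d=0}^\infty2^{d+h_i}\,C\,15^d\,60^{-d}=2^{h_i+1}C,\]
uniformly in $a_i$ and $x_{\pi(i)}$. The same bound holds at the root, where $a_1=0$. Working from the leaves to the root and using $\sum_ih_i=k-1$ completes the proof.
\end{proof}

\section{Random area-preserving homeomorphisms}\label{maps}

We now transfer Proposition \ref{perc} to the hyperbolic plane. In the disc model, identify the boundary with $\RR/\ZZ$ and write $z(x,y):=e^{2\pi i(x+iy)}$ for $y>0$. To a site $v=(n,x)$ we associate the point $z_v:=z(x,b^{-n})$. Every point of $\HH$ is within distance $C$ of some $z_v$.

Two standard results will be used. The first is the Morse lemma (\cite{BH}, Chapter III.H). A $K$-bi-Lipschitz homeomorphism of $\HH$ extends to a homeomorphism of the closed disc, and it maps each geodesic ray or line to within Hausdorff distance $C(K)$ of the geodesic with the corresponding endpoints. In particular, it maps the centre of an ideal triangle to within a bounded distance of the centre of the triangle spanned by the images of the vertices.

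The second is the Douady--Earle extension \cite{DE}. Each orientation-preserving circle homeomorphism $h$ extends continuously to a smooth diffeomorphism $\Phi_h$ of $\DD$. The map $h\mapsto\Phi_h$ is continuous for the $C^\infty$ topology on compact subsets of $\DD$, and $\Phi_{\alpha\circ h\circ\beta}=\alpha\circ\Phi_h\circ\beta$ for all conformal automorphisms $\alpha,\beta$ of $\DD$.

\begin{lemma}\label{ext} There are a constant $K_1$ and a $K_1$-bi-Lipschitz homeomorphism $G$ of $\HH$, depending measurably on the cascade, such that $G$ preserves area and orientation, has boundary values $g$, and satisfies
\begin{equation}\label{where}
d\left(G(z_v),z(g(x),\ell(v))\right)\leq C,\hspace{20pt}\forall v=(n,x).
\end{equation}
\end{lemma}
\begin{proof} The quasisymmetry constant of $g$ is deterministic. Hence the maps $\alpha\circ g\circ\beta$ that fix three given boundary points lie in a deterministic compact family of circle homeomorphisms. By the continuity and naturality of the extension, the first two derivatives of $\Phi_g$ and of its inverse are therefore bounded by $C$ in the hyperbolic metric. In particular, $\Phi_g$ is $C$-bi-Lipschitz, and its Jacobian $J$ with respect to hyperbolic area satisfies $J\asymp1$ and $|\nabla J|\leq C$.

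We correct the Jacobian by integrating along one coordinate, as in \cite{Moser}. Write the points of the upper half-plane model as $s+i/u$. The metric is then $u^2ds^2+u^{-2}du^2$, the area element is $ds\,du$, and $|\partial_sJ|\leq Cu$. Define
\[T(s,u):=(s,w(s,u)),\hspace{20pt}w(s,u):=\int_0^uJ(s,t)\,dt.\]
Then $w\asymp u$, $\partial_uw=J$ and $|\partial_sw|\leq Cu^2$. So $T$ is a $C^1$ diffeomorphism that moves each point by at most $C$. In orthonormal frames its derivative is
\[\left(\begin{array}{cc}w/u&0\\ \partial_sw/(uw)&Ju/w\end{array}\right),\]
which has bounded entries and determinant $J$. Thus $G:=\Phi_g\circ T^{-1}$ is uniformly bi-Lipschitz, preserves area and orientation, and has boundary values $g$.

The point $z_v$ is within distance $C$ of the centre of the ideal triangle with vertices $x$ and $x\pm b^{-n}/4$. By Lemma \ref{geom}(c), the images of these vertices cut the circle into two arcs of length comparable to $\ell(v)$, meeting at $g(x)$, and a third arc of length at least $\frac14$. The centre of the image triangle is therefore within distance $C$ of $z(g(x),\ell(v))$, and the Morse lemma gives (\ref{where}).
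\end{proof}

The next lemma is deterministic. It is a coarse relative of the principle from Brouwer's theory that a periodic chain of discs forces a fixed point \cite{Franks}. Here we need the approximate fixed point to lie on the chain itself.

\begin{lemma}\label{chain} Let $\sigma$ be an orientation-preserving $K$-bi-Lipschitz homeomorphism of $\HH$ that fixes a boundary point. Suppose $k\geq1$ and $z_0,\dots,z_k=z_0$ satisfy $d(\sigma(z_j),z_{j+1})\leq\Delta$ for all $j<k$. Then $d(\sigma(z_j),z_j)\leq C(K,\Delta)$ for some $j$.
\end{lemma}
\begin{proof} Use the upper half-plane model with the fixed point at infinity, so that $\sigma$ induces an increasing homeomorphism $h$ of $\RR$. Write $z_j=(x_j,y_j)$. After a cyclic relabelling and conjugation by an isometry, we can assume that $z_0=(0,1)$ and $y_j\leq1$ for all $j$. By the Morse lemma, $z_{j+1}$ is within distance $C$ of the vertical line above $h(x_j)$, and so
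\[|h(x_j)-x_{j+1}|\leq Cy_{j+1}\leq C.\]
The sequence $(x_j)$ is periodic and takes the value $0$, so there is a $j$ with $x_j\leq0\leq x_{j+1}$. It follows that $h(0)\geq h(x_j)\geq-C$. Similarly $h(0)\leq C$, and hence $|x_1|\leq C$. The same argument, applied to $\sigma^{-1}$ and the reversed sequence, gives $|x_{k-1}|\leq C$.

Since $y_{k-1}\leq1$, the point $z_0$ is thus within distance $C$ of the upward vertical ray from $z_{k-1}$. By the Morse lemma again, $\sigma(z_0)$ is within distance $C$ of the upward vertical ray from $\sigma(z_{k-1})$. This ray starts at height at least $e^{-\Delta}$, and therefore $y_1\geq c$. Together with $y_1\leq1$ and $|x_1|\leq C$, this gives $d(z_1,z_0)\leq C$, whence $d(\sigma(z_0),z_0)\leq C+\Delta$.
\end{proof}

Let $\mathcal{Q}$ be the tessellation of $\HH$ by congruent regular quadrilaterals, five of which meet at each vertex. We call its elements {\it tiles}. A homeomorphism $\sigma$ of $\HH$ defines a directed graph on $\mathcal{Q}$, with an edge from $Q$ to $Q'$ whenever $\sigma(Q)\cap Q'\neq\emptyset$. The directed cycles of this graph, including those of length one, will be called {\it $\sigma$-cycles}. Let $\tilde G$ be the map obtained from the second cascade.

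\begin{proposition}\label{cycles} There is a set $\mathcal{O}\subseteq\mathcal{Q}$, depending measurably on the two cascades, such that\\
(a) for $\sigma=\tilde G^{-1}\circ G$, every $\sigma$-cycle meets $\mathcal{O}$.\\
(b) there is a constant $C_*$ such that, for every realisation of the first cascade,
\[\sum_{A\subseteq\mathcal{Q}:\:|A|=k}\tilde P(A\subseteq\mathcal{O})^m\leq C_*^k,\hspace{20pt}\forall k\geq0.\]
\end{proposition}
\begin{proof} Assign to each tile $Q$ a site $v(Q)$ with $d(z_{v(Q)},Q)\leq C$. Each site is used at most $N$ times, for some constant $N$. Let $\mathcal{O}$ be the set of tiles $Q$ for which $v(Q)$ is open, with $D$ to be chosen.

Because of the centring, $\int_0^1(g-\tilde g)=0$. So $g-\tilde g$ has a zero, and $\sigma$ fixes a boundary point. Along a $\sigma$-cycle, the points $z_{v(Q)}$ satisfy the hypothesis of Lemma \ref{chain} with $K=K_1^2$ and a deterministic $\Delta$. The cycle therefore contains a tile whose site $v=(n,x)$ satisfies $d(G(z_v),\tilde G(z_v))\leq C$. By (\ref{where}), the points $z(g(x),\ell(v))$ and $z(\tilde g(x),\tilde\ell(v))$ are within distance $C$ of each other. As $\ell(v),\tilde\ell(v)\leq1$, this implies
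\[\tilde\ell(v)\asymp\ell(v),\hspace{20pt}\|\tilde g(x)-g(x)\|\leq C\ell(v).\]
Moreover $|\tilde g-g|\leq8/b<\frac12$. Hence $v$ is open if $D$ is a sufficiently large constant, which proves (a).

If $|A|=k\geq1$, then $v(A)$ consists of $j$ sites for some $1\leq j\leq k$. A given set of $j$ sites arises from at most $2^{Nj}$ sets $A$. By Proposition \ref{perc}, the sum in (b) is at most $\sum_{j=1}^k2^{Nj}C^j$, and (b) follows.
\end{proof}

\section{The bi-Lipschitz class of $X$}\label{class}

Let $q$ be a probability distribution on a countable set, with $q(s)>0$ for all $s$. By a {\it $(\lambda,q)$-process} we mean a Poisson process in $\HH$ of intensity $\lambda$ times area, whose points carry independent marks with law $q$. Homeomorphisms act on marked sets by moving the points and keeping their marks, and $K$-equivalence is understood accordingly. The unmarked case corresponds to a single mark. If (A) holds for some $m$, then it holds for all smaller $m$. Under (A) we may therefore fix an admissible $m\leq\frac18$ and use the map $G$ constructed for this value.

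We first describe the configuration in a tile by a label from a countable set. Identify each tile with $[0,1]^2$ by a bi-Lipschitz chart, choosing the charts so that they differ only by isometries of $\HH$. Almost surely no point of the process lies on the boundary of a tile. For a half-open dyadic square $S$, let $|S|$ be its area, and let $3S$ and $5S$ be the $3\times3$ and $5\times5$ blocks of congruent dyadic squares centred at $S$. Given a finite marked set in $(0,1)^2$ and one of its points $x$, let $S(x)$ be the largest dyadic square containing $x$ such that $5S(x)$ lies in $[0,1)^2$ and contains no other point of the set. The {\it label} of the set is the collection of pairs consisting of $S(x)$ and the mark of $x$. The empty set has label $0$. We write $p(a)>0$ for the probability that a $(\lambda,q)$-process has label $a$ in a given tile.

\begin{lemma}\label{labels} (a) There is a constant $K_2$ such that any two marked sets in a tile with the same label are mapped onto each other by a $K_2$-bi-Lipschitz homeomorphism of the tile that fixes its boundary pointwise.\\
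(b) If (A) holds, then $\rho(\lambda):=\sum_{a\neq0}p(a)^{1-m}\rightarrow0$ as $\lambda\rightarrow0$.
\end{lemma}
\begin{proof} If $x\neq y$ and $|S(y)|\leq|S(x)|$, then $S(y)$ is disjoint from $5S(x)$, because $y\notin5S(x)$. So the squares $3S(x)$ have disjoint interiors. Joining $x$ to the corners of $3S(x)$ divides this square into four triangles. The map that is affine on each triangle, fixes the corners, and moves $x$ to any prescribed point of $S(x)$ is uniformly bi-Lipschitz. This proves (a).

For (b), we first check that moving a point $y$ within $S(y)$ does not change the label. It clearly does not change $S(y)$. Let $S$ be a dyadic square containing another point $x$. If $|S|\geq|S(y)|$, then $5S$ either contains $S(y)$ or is disjoint from it. If $|S|<|S(y)|$, then $S$ is disjoint from $5S(y)$, and so $5S$ is disjoint from $S(y)$. In both cases the move does not affect whether $y\in5S$, and thus $S(x)$ is unchanged.

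Consequently, summing over the families of $n$ squares that occur in labels, we have
\[\sum_{\{S_1,\dots,S_n\}}\prod_{i=1}^n|S_i|^{7/8}=\frac1{n!}\int_{(0,1)^{2n}}\prod_{i=1}^n|S(x_i)|^{-1/8}\,dx_1\dots dx_n.\]
Let $\delta_i^-$ be the distance from $x_i$ to the union of $\{x_j:j<i\}$ and the boundary of the unit square. Define $\delta_i^+$ in the same way using $j>i$. By maximality, the side of $S(x_i)$ is at least $c\min\{\delta_i^-,\delta_i^+\}\geq c\delta_i^-\delta_i^+$. By the Cauchy--Schwarz inequality and symmetry, the integral above is at most
\[C^n\int\prod_{i=1}^n(\delta_i^-\delta_i^+)^{-1/4}\leq C^n\int\prod_{i=1}^n(\delta_i^-)^{-1/2}\leq C^nn!.\]
For the last step, integrate over $x_n,\dots,x_1$ in turn, using $\int(\delta_i^-)^{-1/2}dx_i\leq Ci$. A label with squares $S_i$ and marks $s_i$ has probability at most $\prod_iC\lambda|S_i|q(s_i)$. Since $|S_i|^{1-m}\leq|S_i|^{7/8}$, we conclude that
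\[\rho(\lambda)\leq\sum_{n=1}^\infty\left(C\lambda^{1-m}\sum_sq(s)^{1-m}\right)^n,\]
which tends to $0$ with $\lambda$.
\end{proof}

For a finite set $\Lambda\subseteq\mathcal{Q}$ and a marked set $Z$, let $[Z]_\Lambda$ be the vector of labels of $Z$ in the tiles of $\Lambda$. For a vector $a=(a_Q)$ of labels, put $p(a):=\prod_Qp(a_Q)$. The following lemma is the reason for our interest in $\sigma$-cycles. Its proof uses the observation, familiar for Boolean networks \cite{Aracena}, that a fixed point of a network is determined by its values on any set that meets all the cycles.

\begin{lemma}\label{count} Let $Z$ be a $(\lambda,q)$-process and $\sigma$ a deterministic area-preserving homeomorphism of $\HH$. Let $\Lambda\subseteq\mathcal{Q}$ be finite, and suppose that $O\subseteq\Lambda$ meets every $\sigma$-cycle contained in $\Lambda$. Then, for every vector $\alpha$ of labels on $O$,
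\[\sum_{a:\:a|_O=\alpha}P\left([\sigma(Z)]_\Lambda=a\:\big|\:[Z]_\Lambda=a\right)\leq1.\]
\end{lemma}
\begin{proof} For each $Q\in\Lambda$ and each label $l$, sample a configuration $\omega_{Q,l}$ in $Q$ conditioned to have label $l$. Also sample an unconditioned configuration $\omega$ outside the tiles of $\Lambda$, and take all these samples to be independent. Then $Z^a:=\omega\cup\bigcup_{Q\in\Lambda}\omega_{Q,a_Q}$ has the conditional law of $Z$ given $[Z]_\Lambda=a$. The sum in the statement is therefore the expected number of solutions $a$ of
\[[\sigma(Z^a)]_\Lambda=a,\hspace{20pt}a|_O=\alpha.\]
Suppose that $a$ and $a'$ are distinct solutions, and let $\Gamma\subseteq\Lambda\setminus O$ be the set of tiles at which they differ. If $Q'\in\Gamma$, then $\sigma(Z^a)$ and $\sigma(Z^{a'})$ differ in $Q'$. But $Z^a$ and $Z^{a'}$ differ only in the tiles of $\Gamma$, so $\sigma(Q)\cap Q'\neq\emptyset$ for some $Q\in\Gamma$. Every element of the finite non-empty set $\Gamma$ thus has a predecessor in $\Gamma$. Hence $\Gamma$ contains a $\sigma$-cycle, which is a contradiction. So there is at most one solution.
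\end{proof}

Now let $X$ and $Y$ be $(\lambda,q)$-processes, independent of each other and of the cascades. For finite $\Lambda\subseteq\mathcal{Q}$, define the likelihood ratio
\[L(X,a):=\frac{P\left([G^{-1}(X)]_\Lambda=a\:\big|\:X\right)}{p(a)},\hspace{20pt}L_\Lambda:=L(X,[Y]_\Lambda).\]
If $L_\Lambda>0$, then some realisation of $G$ satisfies $[G^{-1}(X)]_\Lambda=[Y]_\Lambda$.

\begin{proposition}\label{moment} Suppose (A) holds and $C_*\rho(\lambda)\leq\frac12$. Then $P(L_\Lambda>0)\geq2^{-1/m}$ for every finite $\Lambda\subseteq\mathcal{Q}$.
\end{proposition}
\begin{proof} We have $EL_\Lambda=1$. By H\"older's inequality, it is therefore enough to show that $E(L_\Lambda^{1+m})\leq2$. Put $Z:=G^{-1}(X)$ and $\zeta:=[Z]_\Lambda$. Since $G$ preserves area, $Z$ is a $(\lambda,q)$-process independent of both cascades. By the definition of $L$,
\[E(L_\Lambda^{1+m})=E\sum_ap(a)L(X,a)^{1+m}=E\left(L(X,\zeta)^m\right).\]
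We compute $L(X,\zeta)$ using the copy $\tilde G$. With $\sigma=\tilde G^{-1}\circ G$ we have $\tilde G^{-1}(X)=\sigma(Z)$. Hence $L(X,\zeta)=\sum_{A\subseteq\Lambda}M_A$, where
\[M_A:=\frac1{p(\zeta)}\,\tilde P\left([\sigma(Z)]_\Lambda=\zeta,\ \{Q\in\mathcal{O}\cap\Lambda:\zeta_Q\neq0\}=A\right).\]
Note that $M_A=0$ unless all the labels of $\zeta$ on $A$ are non-zero.

Fix the first cascade, and write $E_Z$ for expectation over $Z$. Let $\alpha$ be a vector of non-zero labels on $A$. By Fubini's theorem,
\[E_Z\left(M_A\mathbf{1}_{\{\zeta|_A=\alpha\}}\right)=\tilde E\left(\mathbf{1}_{\{A\subseteq\mathcal{O}\}}\sum_aP_Z\left([\sigma(Z)]_\Lambda=a\:\big|\:[Z]_\Lambda=a\right)\right),\]
where the sum is over vectors $a$ equal to $\alpha$ on $A$ and to $0$ on $(\mathcal{O}\cap\Lambda)\setminus A$. By Proposition \ref{cycles}(a) and Lemma \ref{count}, this sum is at most $1$. The event $\{\zeta|_A=\alpha\}$ has probability $p(\alpha)$, so H\"older's inequality gives
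\[E_Z\left(M_A^m\mathbf{1}_{\{\zeta|_A=\alpha\}}\right)\leq p(\alpha)^{1-m}\tilde P(A\subseteq\mathcal{O})^m.\]
We sum over $\alpha$ and $A$, using $(\sum_AM_A)^m\leq\sum_AM_A^m$ and Proposition \ref{cycles}(b), to obtain
\[E_Z\left(L(X,\zeta)^m\right)\leq\sum_{A\subseteq\Lambda}\rho(\lambda)^{|A|}\tilde P(A\subseteq\mathcal{O})^m\leq\sum_{k=0}^\infty(C_*\rho(\lambda))^k\leq2.\]
Averaging over the first cascade finishes the proof.
\end{proof}

The main result now follows by compactness and a zero-one law.

\begin{theorem}\label{main} Let $\lambda,\lambda'>0$, let $X$ be a $(\lambda,q)$-process, and let $Y$ be an independent $(\lambda',q)$-process.\\
(a) If (A) holds, and in particular in the unmarked case, then there is a constant $K=K(\lambda,\lambda',q)$ such that $X$ and $Y$ are $K$-equivalent, $P$-a.s.\\
(b) If (A) fails, then $P$-a.s.\ there is no Lipschitz map from $X$ to $Y$ that preserves marks.
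\end{theorem}
\begin{proof} In the upper half-plane, the map $(x,y)\mapsto(tx,y)$ is $\max\{t,t^{-1}\}$-bi-Lipschitz and multiplies area by $t$. It therefore turns a $(\lambda,q)$-process into a $(\lambda/t,q)$-process. By Lemma \ref{labels}(b), in proving (a) we may thus assume that $\lambda=\lambda'$ and $C_*\rho(\lambda)\leq\frac12$.

Let $(\Lambda_n)$ be finite sets increasing to $\mathcal{Q}$. By Proposition \ref{moment}, with probability at least $2^{-1/m}$ we have $L_{\Lambda_n}>0$ for infinitely many $n$. For each such $n$, choose a realisation $G_n$ of $G$ with $[G_n^{-1}(X)]_{\Lambda_n}=[Y]_{\Lambda_n}$. Apply Lemma \ref{labels}(a) in each tile of $\Lambda_n$, and use the identity elsewhere. This gives a $K_2$-bi-Lipschitz homeomorphism $H_n$ of $\HH$ that preserves every tile and maps $Y$ onto $G_n^{-1}(X)$ in the tiles of $\Lambda_n$. Then $F_n:=G_n\circ H_n$ is orientation-preserving and $K_1K_2$-bi-Lipschitz, and the marked sets $F_n^{-1}(X)$ and $Y$ coincide in the tiles of $\Lambda_n$.

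By (\ref{where}), the images under $F_n$ of a base point $o$ stay in a bounded set. Along a subsequence, $F_n$ and $F_n^{-1}$ therefore converge locally uniformly to an orientation-preserving $K_1K_2$-bi-Lipschitz homeomorphism $F$ and its inverse. If $y\in Y$, then for large $n$ the point $F_n(y)$ belongs to $X$ and has the same mark as $y$. As $X$ is locally finite, the same is true of $F(y)$. If $x\in X$, then the points $F_n^{-1}(x)$ stay bounded, so they belong to $Y$ for large $n$, and hence $F^{-1}(x)\in Y$. Thus $F(Y)=X$.

We have shown that $X$ and $Y$ are $K_1K_2$-equivalent with positive probability. This event is a projection of a Borel set, so it is measurable for the completed law of $(X,Y)$. It is invariant under applying a hyperbolic translation to both processes. Such a translation is mixing for $(X,Y)$, because disjoint regions are independent. The event therefore has probability one, which proves (a).

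For (b), note that a Lipschitz map $F:X\rightarrow Y$ satisfies $d(o,F(x))\leq K(1+d(o,x))$ for all $x\in X$, for some integer $K\geq1$. Fix $K$, and put $\varepsilon:=1/(4K)$ and $\tau(\delta):=\sum_{s:\:q(s)\leq\delta}q(s)$. Since (A) fails,
\[\infty=\sum_sq(s)^{1-\varepsilon/2}\leq\sum_{j=0}^\infty2^{(j+1)\varepsilon/2}\tau(2^{-j}).\]
Hence $\tau(\delta)\geq\delta^\varepsilon$ along a sequence $\delta\rightarrow0$. For such $\delta$, define $r$ by $e^r=\delta^{-2\varepsilon}$. The number of points of $X$ within distance $r$ of $o$ whose mark $s$ has $q(s)\leq\delta$ is Poisson with mean at least $c\delta^{-\varepsilon}$. With probability tending to one there is such a point, and we select the one nearest to $o$. Given $X$, the probability that $Y$ has a point with the same mark within distance $K(1+r)$ of $o$ is at most $C\delta e^{Kr}=C\delta^{1/2}$. So for each $K$ a map of the required kind exists with probability zero.
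\end{proof}

\begin{corollary}\label{qc} There is a deterministic locally finite set $Z_0\subseteq\DD$ with the following property. For each $\lambda>0$ there is a constant $K$ such that an unmarked Poisson process $X$ of intensity $\lambda$ is $K$-equivalent to $Z_0$, $P$-a.s. In particular, $P$-a.s.\ there is a $K^2$-quasiconformal homeomorphism from $\DD\setminus X$ onto $\DD\setminus Z_0$.
\end{corollary}
\begin{proof} For $\lambda=1$, Theorem \ref{main} and Fubini's theorem show that almost every sample of $Y$ can serve as $Z_0$. Other intensities are reduced to this one by the maps $(x,y)\mapsto(tx,y)$. Finally, the hyperbolic metric is conformal to the Euclidean one, so an orientation-preserving $K$-bi-Lipschitz homeomorphism of $\HH$ is $K^2$-quasiconformal.
\end{proof}

We end by showing that Theorem \ref{main}(a) has no Euclidean analogue, even if the map is only required to be defined on the points.

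\begin{proposition}\label{euclid} Let $X$ and $Y$ be independent homogeneous Poisson processes in $\RR^n$, where $n\geq1$. Then $P$-a.s.\ there is no bi-Lipschitz map from $X$ into $Y$.
\end{proposition}
\begin{proof} Fix an integer $K\geq1$. Let $E_R$ be the event that $X$ has two points at distance at most $1/R$ in $\{R\leq|x|\leq2R\}$, while $Y$ has no two points at distance at most $K/R$ in $\{R/(2K)\leq|y|\leq4KR\}$. If there is a $K$-bi-Lipschitz map from $X$ into $Y$, then $E_R$ fails for all large $R$.

For large $R$, the first annulus contains $cR^{2n}$ disjoint balls of diameter $1/R$. Each of them contains two points of $X$ with probability at least $cR^{-2n}$. For the second annulus, there is a family of $CR^{2n}$ balls of radius $2K/R$ such that every pair at distance at most $K/R$ lies in one of them. Each of these contains two or more points of $Y$ with probability at most $CR^{-2n}$. By independence and the Harris inequality, $P(E_R)\geq c$ for all large $R$. The events $E_R$ are independent along a sufficiently rapidly increasing sequence of radii, so $P$-a.s.\ infinitely many of them occur.
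\end{proof}

\end{document}
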